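# Log-concave measures, Friedgut's theorem, and influences

Claude

*Autonomous unpublished manuscript*

**Abstract.** – *We prove Friedgut's junta theorem for every log-concave measure and every norm on $\mathbb R^n$. A bounded function whose gradient is bounded on average is close to a function of a number of linear forms that is independent of the dimension, the measure and the norm. In particular, the theorem holds with coordinates on every convex subset of the cube. We also prove the Kahn–Kalai–Linial theorem for the geometric influences of every isotropic log-concave measure, with a bound that matches the optimal one for products up to a factor $\log\log n$. The Prékopa–Leindler inequality takes the place of hypercontractivity.*

## 1. Introduction

Two basic theorems describe how a subset $A$ of the discrete cube $\{-1,+1\}^n$ depends on its coordinates. Let $a$ be the uniform measure of $A$, and $I_i(A)$ the probability that flipping the $i$-th coordinate changes membership in $A$. J. Kahn, G. Kalai and N. Linial [K-K-L] proved that
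$$\max_i I_i(A)\ \ge\ c\,a(1-a)\,\frac{\log n}{n}. \tag{1}$$
E. Friedgut [F] proved that if $\sum_i I_i(A)\le I$, then $A$ is within $\varepsilon$ of a set determined by $e^{CI/\varepsilon}$ coordinates (a "junta"). Both results come from hypercontractivity, as does Talagrand's refinement [T] of (1).

For a probability measure $\mu$ on $\mathbb R^n$, the corresponding notion is the geometric influence $I_i(A)=\|\partial_i\mathbf 1_A\|_{L^1(\mu)}$ of N. Keller, E. Mossel and A. Sen [K-M-S]. For products of the measures $c_\alpha e^{-|x|^\alpha}dx$, they obtained the optimal bound
$$\max_i I_i(A)\ \ge\ c(\alpha)\,a(1-a)\,\frac{(\log n)^{1-1/\alpha}}{n}. \tag{2}$$
The limiting case $\alpha=\infty$ corresponds to the solid cube [B-K-K-K-L]. D. Cordero-Erausquin and M. Ledoux [CE-L] gave a semigroup proof of (2) for $1<\alpha\le2$. It extends to products of hypercontractive measures with curvature bounded below and to the sphere, but it does not reach $\alpha>2$. Continuous forms of Friedgut's theorem appear in [K-M-S], [A] and [Bou].

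These arguments need a product structure, or directions that commute with a hypercontractive semigroup. The extension to non-product measures is singled out in [K-M-S] as the main challenge, and T. Austin [A] raises the same question for the junta theorem. The known results for dependent variables concern monotonic measures, with another notion of influence [G-G], and weakly dependent discrete spins [K-L-M-M], [C-C-Z].

The purpose of this paper is to show that convexity alone is enough. Let $\mu$ be any centered log-concave measure and $\|\cdot\|$ any norm, with dual $\|\cdot\|_*$. Let $f:\mathbb R^n\to[0,1]$ satisfy
$$\int\|x\|\,d\mu\ \int\|\nabla f\|_*\,d\mu\ \le\ I,\qquad I\ge1. \tag{3}$$
We prove that $f$ is computed, up to an error $\varepsilon\le1/2$ in $L^1(\mu)$, by $\exp((I/\varepsilon)^C)$ adaptive linear threshold queries. Hence $f$ is close to a function of $\exp\exp((I/\varepsilon)^C)$ linear forms. These forms can be taken among the extreme points of the dual ball, so for the $\ell^\infty$-norm they are coordinates.

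For influences, we prove that if $\mu$ is isotropic and log-concave and $\frac14\le\mu(A)\le\frac34$, then
$$\max_i I_i(A)\ \ge\ \frac{c}{\int|x|_\infty\,d\mu}\cdot\frac{\log n}{n\log\log n}. \tag{4}$$
This explains the exponent in (2), where $\int|x|_\infty d\mu$ is of order $(\log n)^{1/\alpha}$. Up to the factor $\log\log n$, we obtain (2) for all $1\le\alpha\le\infty$ from the covariance and the tails of the individual coordinates. We do not know whether this factor, or the second exponential in the number of linear forms, can be removed.

Hypercontractivity is not available here. A log-concave measure need not satisfy a logarithmic Sobolev inequality. The sub-Gaussian ones do [O], but the Gaussian example shows that this property alone cannot give more than $\sqrt{\log n}$. We use instead the expansion of small sets,
$$\mu\big((1-t)B+t\operatorname{supp}\mu\big)\ge\mu(B)^{1-t},$$
whose isoperimetric use goes back to [Bob]. It is combined with the recent solutions of the slicing and Kannan–Lovász–Simonovits (KLS) problems.

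The paper has two main parts, which are independent of each other. Section 2 proves the junta theorem and Section 3 the bounds on influences.

We end this introduction with the framework common to both parts. A probability measure $d\mu=e^{-V}dx$ is log-concave if $V:\mathbb R^n\to(-\infty,+\infty]$ is convex. It is isotropic if it is centered with identity covariance. Marginals and normalized restrictions to convex sets are again log-concave. We write $|\cdot|$ for the Euclidean and Hilbert–Schmidt norms, $|\cdot|_p$ for the $\ell^p$-norms, and $\|\cdot\|_p$ for the norms of $L^p(\mu)$. The letters $c,C$ denote positive numerical constants. The standard facts on Gaussian processes and concentration that we use are in [L-T] and [L].

Three results on a log-concave $\mu$ are taken for granted. The first is the Prékopa–Leindler inequality: if $0<t<1$ and $\varphi,\psi\ge0$ satisfy $\psi((1-t)x+ty)\ge\varphi(x)^{1-t}$ for all $x,y$ in the support of $\mu$, then
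$$\int\psi\,d\mu\ \ge\ \Big(\int\varphi\,d\mu\Big)^{1-t}. \tag{5}$$
The second is the KLS inequality, proved by P. Bizeul, B. Klartag and J. Lehec [B-K-L] from a criterion of Song and Zhang (see also [B-K]): if $\Sigma$ is the covariance of $\mu$ and $f\in L^2(\mu)$ is locally Lipschitz, then
$$\operatorname{Var}_\mu(f)\ \le\ C\int\langle\Sigma\nabla f,\nabla f\rangle\,d\mu. \tag{6}$$
The third is the slicing theorem [K-L]: the density of an isotropic log-concave measure on $\mathbb R^k$ satisfies
$$\sup e^{-V}\le C^k. \tag{7}$$
For $k=1$ the bound is classical and equal to $1$.

We also need a transport estimate. Fix a norm, and let $\nu_0\le\mu$ and $\nu_1\le b\mu$, $0<b\le1$, be measures of the same mass. Let $W$ be the infimum of $\int\|x-y\|\,d\pi$ over their couplings $\pi$. Then $\nu_0$ and $\nu_1$ are joined by measures $\nu_t\le b^t\mu$, $0\le t\le1$, such that for every locally Lipschitz $f:\mathbb R^n\to[0,1]$ and every $r>0$,
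$$\int f\,d\nu_0-\int f\,d\nu_t\ \le\ tr\int\|\nabla f\|_*\,d\mu+\frac Wr. \tag{8}$$
Estimates of this kind are familiar (cf. [DP-F]). We give the argument because the norm is arbitrary.

Suppose first that the supports are compact, and let $T$ be the optimal map for a smooth, uniformly convex cost function of $x-y$. It is known that $T$ is almost everywhere differentiable, that $DT$ has real nonnegative eigenvalues, and that the maps $T_t=(1-t)\mathrm{Id}+tT$ are essentially injective and satisfy the Jacobian equation ([G-M], [CE-G-H], [V, Chapters 8–11]). Since $\det DT_t\ge(\det DT)^t$ and $V$ is convex, the density $\rho_t$ of $(T_t)_\#\nu_0$ with respect to $\mu$ satisfies
$$\rho_t(T_t)\le\rho_0^{1-t}\rho_1(T)^t\le b^t.$$
Let the cost converge to $\|x-y\|$. For general supports, apply this to the marginals of an optimal coupling restricted to large compact sets. A weak limit is a coupling $\pi$ of cost $W$ whose images $\nu_t$ under $(x,y)\mapsto(1-t)x+ty$ satisfy $\nu_t\le b^t\mu$. The pairs with $\|x-y\|>r$ have mass at most $W/r$. Integrating $\nabla f$ along the other segments gives (8).

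As a consequence, for $f$ and $r$ as above, there is a $(1/r)$-Lipschitz function $\tilde f:(\mathbb R^n,\|\cdot\|)\to[0,1]$ with
$$\|f-\tilde f\|_1\ \le\ r\int\|\nabla f\|_*\,d\mu. \tag{9}$$
Indeed, by the Hahn–Banach and Kantorovich–Rubinstein theorems, the distance from $f$ to the $(1/r)$-Lipschitz functions is the supremum of $\int fg\,d\mu-W(g_+\mu,g_-\mu)/r$ over all $g$ with mean zero and $|g|\le1$. Apply (8) with $b=t=1$. The distance is attained by truncation and compactness.

Finally, the geometric influences of a Borel set $A$ are defined by
$$I_i(A)=\int_\Omega e^{-V}\,d|\partial_i\mathbf 1_A|,$$
where $\Omega$ is the interior of the support of $\mu$. The value is $+\infty$ if $\partial_i\mathbf 1_A$ is not a measure on $\Omega$. For product measures and regular sets, this is the definition of [K-M-S]. Let $\rho$ be a smooth probability density with compact support in $\Omega$, and put $f_t(x)=\int\mathbf 1_A((1-t)x+ty)\rho(y)\,dy$. Each $f_t$ is smooth, with values in $[0,1]$ and bounded gradient. By convexity, $V((1-t)x+ty)\le V(x)+O(t)$ uniformly in $x$ and in $y\in\operatorname{supp}\rho$. Hence, as $t\to0$,
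$$\|f_t-\mathbf 1_A\|_1\to0,\qquad\limsup\|\partial_if_t\|_1\le I_i(A),\quad i=1,\dots,n. \tag{10}$$

## 2. Log-concavity and Friedgut's theorem

By a *tree of depth $m$* we mean a partition of $\mathbb R^n$ built in $m$ rounds. In each round, every current cell may be cut in two by a hyperplane $\{\langle\theta,x\rangle=\text{const}\}$ that depends on the cell. We call $\theta$ the direction of the cut.

**Theorem 1.** *Let $\mu$ be a centered log-concave measure and $\|\cdot\|$ a norm on $\mathbb R^n$. Let $f:\mathbb R^n\to[0,1]$ be locally Lipschitz and satisfy (3), and let $0<\varepsilon\le1/2$. There are a tree of depth at most $\exp((I/\varepsilon)^C)$ and a function $g$, constant on its cells, such that*
$$\|f-g\|_1\le\varepsilon.$$
*The direction of each cut is an average of at most $(I/\varepsilon)^C$ extreme points of the dual unit ball. In particular, $g$ is a function of at most $\exp\exp((I/\varepsilon)^C)$ linear forms, each of them such an extreme point.*

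The main work concerns Lipschitz functions in the following *normalized setting*: $\mu$ is isotropic and its support has diameter at most $1$ for $\|\cdot\|$. Let $\Theta$ be the dual unit ball. For $\theta\in\Theta$ we then have $|\langle\theta,x\rangle|\le1$ on the support, and so $|\theta|\le1$.

For the Gaussian measure, Sudakov's minoration shows that a set of gradients of bounded width has bounded metric entropy. Compactness of this kind underlies the low-complexity results of [E] and the Gaussian junta theorem for norms (see [N] and the references there). It fails for the cube, where $\Theta$ is an $\ell^1$-ball and contains $n$ well-separated points. The first lemma restores compactness locally, after a small deformation of $\Theta$. The Gaussian width of a set $U$ is $\mathbb E\sup_{\theta\in U}\langle G,\theta\rangle$, where $G$ is a standard Gaussian vector.

**Lemma 2.** *In the normalized setting, equip $\Theta$ with the Euclidean distance. For $0<s\le1/2$, there is a $1$-Lipschitz map $q:\Theta\to\Theta$ such that $|q(w)-w|\le Cs^{1/4}$ for all $w$, and such that $q(U)$ has Gaussian width at most $C$ whenever $U\subset\Theta$ has diameter at most $s$.*

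*Proof.* Put $\eta=s^{3/2}/8$ and
$$\Lambda(\theta)=\eta\log\int e^{\langle\theta,x\rangle/\eta}\,d\mu(x).$$
This function is convex, and $0\le\Lambda\le1$ on $\Theta$. For $b\in\Theta$, let $\mu_b$ be the probability measure proportional to $e^{\langle b,x\rangle/\eta}\mu$. It is log-concave, and $\mu_b\le e^{1/\eta}\mu$.

Let $E_b$ be spanned by the eigenvectors of the covariance of $\mu_b$ with eigenvalue at most $c_0$, and let $k=\dim E_b$. The marginal of $\mu_b$ on $E_b$ gives mass at least $1/2$ to a ball of radius $\sqrt{2c_0k}$. By (7), the marginal of $\mu$ gives this ball mass at most $e^{-k}$ if the numerical constant $c_0$ is small enough. Hence $k\le2/\eta$.

The barycenter of $\mu_b$ is $\nabla\Lambda(b)$. With $Y=\langle\theta-b,x-\nabla\Lambda(b)\rangle/\eta$, we have
$$\Lambda(\theta)-\Lambda(b)-\langle\nabla\Lambda(b),\theta-b\rangle=\eta\log\Big(1+\int(e^Y-1-Y)\,d\mu_b\Big)\ge0.$$
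If $\operatorname{dist}(\theta-b,E_b)\ge\eta$, then $Y$ has variance at least $c_0$, so its density is at most $c_0^{-1/2}$. The right-hand side is then at least $c_1\eta$, with $c_1>0$ numerical.

Now let $S\subset\Theta$ be a finite set of diameter at most $s$, with mutual distances larger than $4\eta$, and let $b$ be its average. By comparing volumes in $E_b$, at most $(1+s/\eta)^{2/\eta}$ points of $S$ lie within $\eta$ of $b+E_b$. Therefore
$$\#S\ge2(1+s/\eta)^{2/\eta}\quad\Longrightarrow\quad\frac1{\#S}\sum_{\theta\in S}\Lambda(\theta)-\Lambda(b)\ge\frac{c_1\eta}2. \tag{11}$$

Set $\beta=4s^2/(c_1\eta)$, and let $q_s(w)$ be the minimizer of $|\theta-w|^2+\beta\Lambda(\theta)$ over $\theta\in\Theta$. This is the proximal map of a convex function, so it is $1$-Lipschitz. Comparison with $\theta=w$ gives $|q_s(w)-w|\le\sqrt\beta\le Cs^{1/4}$.

Let $U$ have diameter at most $s$, and suppose that the set $S$ above is contained in $q_s(U)$. Write its points as $\theta=q_s(w_\theta)$ with $w_\theta\in U$. Comparing $\theta$ with $b$ gives
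$$\beta\big(\Lambda(\theta)-\Lambda(b)\big)\le2\langle\theta-b,w_\theta-b\rangle-|\theta-b|^2.$$
In the average over $S$, we may replace $w_\theta-b$ by $w_\theta-w_0$ for a fixed $w_0\in U$. The average of the right-hand side is thus at most $s^2$. Since $\beta c_1\eta/2=2s^2$, the conclusion of (11) fails, and hence so does its hypothesis. Taking $S$ maximal, we find that $q_s(U)$ is a union of at most $\exp(Cs^{-7/4})$ sets of diameter at most $8\eta=s^{3/2}$.

Finally, put $s_k=s^{(3/2)^k}$ and $q=\lim_kq_{s_k}\circ\cdots\circ q_{s_0}$. The limit exists and is $1$-Lipschitz, and it moves points by at most $C\sum_ks_k^{1/4}\le C's^{1/4}$. For every $k$, the set $q(U)$ is covered by $\exp(Cs_k^{-7/4})$ sets of diameter at most $s_{k+1}$. By Dudley's entropy bound, its Gaussian width is at most $C\sum_ks_k\cdot s_k^{-7/8}\le C'$. ∎

The next statement is the heart of the proof. It is here that (5) replaces hypercontractivity.

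**Proposition 3.** *In the normalized setting, let $f$ be bounded and $1$-Lipschitz on $(\mathbb R^n,\|\cdot\|)$, and let $0<\delta\le1/2$. There are a $C^1$ function $u$ with $|u-f|\le\delta$ and $\nabla u\in\Theta$ everywhere, and a subspace $E$, such that*
$$\dim E\le\exp(C\delta^{-20}),\qquad\int\operatorname{dist}(\nabla u,E)^2\,d\mu\le C\delta^2.$$

*Proof.* Take the Lasry–Lions regularization [L-L]
$$u(x)=\sup_y\,\inf_z\Big[f(x+z)+\frac{|z-y|^2}{4\delta}-\frac{|y|^2}{2\delta}\Big]. \tag{12}$$
Its gradient is $(1/\delta)$-Lipschitz for the Euclidean norm. The formula shows that $u$ is $1$-Lipschitz for $\|\cdot\|$, so $\nabla u\in\Theta$. Since $f$ is also $1$-Lipschitz for $|\cdot|$, we have $f-\delta\le u\le f$.

The function $y\mapsto u(x+y)-u(x'+y)$ is bounded by $\|x-x'\|$ in absolute value, and its gradient is $(2/\delta)$-Lipschitz. Taylor's formula at the origin gives
$$|\nabla u(x)-\nabla u(x')|^2\le\frac8\delta\,\|x-x'\|. \tag{13}$$
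Apply Lemma 2 with $s=\delta^4$, and put $F=q\circ\nabla u$ and $t=\delta^9/16$. Then $|F|\le1$ and $|F-\nabla u|\le C\delta$. By (13), the image under $F$ of any $\|\cdot\|$-ball of radius $t$ has Gaussian width at most $C$.

Let $\lambda=C_1\delta^{-10}$, with $C_1$ a large constant, and let $N=\lceil\delta^{-12}e^{2\lambda^2}\rceil$. Let $E$ be spanned by the $N$ leading eigenvectors of $\int F\otimes F\,d\mu$ (take $E=\mathbb R^n$ if $N\ge n$), and let $P$ be the orthogonal projection onto $E^\perp$. The matrix $\int PF\otimes PF\,d\mu$ has trace at most $1$ and operator norm at most $1/N$. Hence
$$\iint\langle PF(x),PF(y)\rangle^2\,d\mu(x)\,d\mu(y)\le\frac1N. \tag{14}$$
It suffices to show that the open set $B=\{|PF|>\delta\}$ has measure less than $\delta^2$. Assume the contrary.

On $B$, put $\widehat F=PF/|PF|$, and consider the random functions
$$\varphi(x)=\mathbf 1_B(x)\,e^{\lambda\langle G,\widehat F(x)\rangle},\qquad\psi(z)=\sup_{\|x-z\|\le t}\varphi(x)^{1-t}.$$
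They satisfy the hypothesis of (5), because the support has diameter at most $1$. We estimate the expectation of both sides of (5).

The variable $Z=e^{-\lambda^2/2}\int\varphi\,d\mu$ has mean $\mu(B)$. Since $e^{\lambda^2r}\le1+|r|e^{\lambda^2}$ for $|r|\le1$, inequality (14) gives
$$\mathbb EZ^2=\int_B\int_Be^{\lambda^2\langle\widehat F(x),\widehat F(y)\rangle}\,d\mu\,d\mu\le\mu(B)^2+\frac{e^{\lambda^2}}{\delta^2\sqrt N}\le2\mu(B)^2.$$
By the Paley–Zygmund inequality, $Z\ge\delta^2/2$ with probability at least $1/8$. Thus
$$\mathbb E\Big(\int\varphi\,d\mu\Big)^{1-t}\ge\frac{\delta^2}{16}\,e^{(1-t)\lambda^2/2}.$$

For the other side, fix $z$ within distance $t$ of a point of $B$ (otherwise $\psi(z)=0$). The supremum of $\langle G,\widehat F(x)\rangle$ over $x\in B$ with $\|x-z\|\le t$ is a $1$-Lipschitz function of $G$. Its mean is at most $C/\delta$ by the Sudakov–Fernique comparison, since $y\mapsto y/|y|$ is $(1/\delta)$-Lipschitz on $\{|y|>\delta\}$. Gaussian concentration gives
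$$\mathbb E\psi(z)\le\exp\Big(\frac{C\lambda}\delta+\frac{(1-t)^2\lambda^2}2\Big).$$
Combining the two estimates with (5), we get
$$\tfrac12\,t(1-t)\lambda^2\le\frac{C\lambda}\delta+\log\frac{16}{\delta^2}.$$
This is false when $C_1$ is large enough. ∎

It remains to pass from the gradient to the function. Conditioning on the projection onto $E$ is not enough, because it may create directions of large variance. We use hyperplane bisections instead, as in the localization method [L-S], and control their number by a potential. For positive definite matrices $\Gamma$ and $\Sigma$, put
$$\Psi(\Sigma)=\operatorname{Tr}(\Gamma^{-1}\Sigma)-\log\det(\Gamma^{-1}\Sigma)-n\ \ge\ 0.$$

**Lemma 4.** *Let $\nu$ be log-concave with covariance $\Sigma$, and let $\theta\ne0$. Let $\nu_\pm$ be the normalized restrictions of $\nu$ to the two sides of the median hyperplane with direction $\theta$, and let $\Sigma_\pm$ be their covariances. Then*
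$$\frac{\Psi(\Sigma_+)+\Psi(\Sigma_-)}2\ \le\ \Psi(\Sigma)+C-\frac{\langle\Sigma\theta,\theta\rangle}{16\,\langle\Gamma\theta,\theta\rangle}.$$

*Proof.* Center $\nu$, and let $\pm z$ be the barycenters of $\nu_\pm$. Then $\frac12(\Sigma_++\Sigma_-)=\Sigma-z\otimes z$. The number $|\langle\theta,z\rangle|$ is the mean deviation of $\langle\theta,x\rangle$ from its median, which is at least $\frac14\langle\Sigma\theta,\theta\rangle^{1/2}$ by the one-dimensional density bound. So the trace term decreases on average by
$$\langle\Gamma^{-1}z,z\rangle\ge\frac{\langle\theta,z\rangle^2}{\langle\Gamma\theta,\theta\rangle}\ge\frac{\langle\Sigma\theta,\theta\rangle}{16\,\langle\Gamma\theta,\theta\rangle}.$$

The change in the determinant term is affinely invariant, so we may take $\nu$ isotropic. Then $|z|\le1$. Since $\nu_\pm\le2\nu$, the one-dimensional marginals of $\nu_\pm$ have density at most $2$, and so $\Sigma_\pm\ge\mathrm{Id}/48$.

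For a symmetric matrix $Q$, (6) gives $\operatorname{Var}_\nu\langle Qx,x\rangle\le C|Q|^2$. The means of $\langle Qx,x\rangle$ under $\nu_\pm$ and $\nu$ therefore differ by at most $C|Q|$, which shows that $|\Sigma_\pm-\mathrm{Id}|\le C$. Since $\log r\ge r-1-C(r-1)^2$ for $r\ge1/48$, we conclude that
$$\tfrac12(\log\det\Sigma_++\log\det\Sigma_-)\ge-|z|^2-C\ge-C'.\qquad∎$$

*Proof of Theorem 1.* First consider the situation of Proposition 3, with $u$ and $E$ as given there. Let $\Gamma$ be equal to $\delta^2\,\mathrm{Id}$ on $E$ and to $\mathrm{Id}$ on $E^\perp$, so that $\Psi(\mathrm{Id})\le\delta^{-2}\dim E$. Let $\Theta_k$ be the set of averages of $k=\lceil\delta^{-2}\rceil$ extreme points of $\Theta$, with repetitions allowed.

Call a cell *active* if the covariance $\Sigma$ of $\mu$ conditioned on it satisfies
$$\langle\Sigma\theta,\theta\rangle>C_0\langle\Gamma\theta,\theta\rangle\quad\text{for some }\theta\in\Theta_k.$$
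In each round, cut every active cell at the median of such a direction. By Lemma 4, if $C_0$ is large, the $\mu$-average of $\Psi$ over the cells decreases by at least the total measure of the active cells. This average stays nonnegative, and the measure of the active cells never increases. After $\lceil\delta^{-4}\dim E\rceil$ rounds, the active cells therefore have total measure at most $\delta^2$.

Consider an inactive cell and any $\theta\in\Theta$. Following Maurey's sampling argument, let $\theta'\in\Theta_k$ be the average of $k$ independent random extreme points with mean $\theta$. Then
$$\langle\Sigma\theta,\theta\rangle\le\mathbb E\langle\Sigma\theta',\theta'\rangle\le C_0\,\mathbb E\langle\Gamma\theta',\theta'\rangle\le C_0\Big(\langle\Gamma\theta,\theta\rangle+\frac1k\Big)\le C_0\big(\operatorname{dist}(\theta,E)^2+2\delta^2\big).$$
Let $g$ be the conditional expectation of $u$ on the cells. Apply (6) on each inactive cell, using the last bound with $\theta=\nabla u(x)$. On the active cells, use that $u$ oscillates by at most $1$ on the support. Proposition 3 then gives $\|u-g\|_2\le C\delta$, and hence
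$$\|f-g\|_2\le C\delta, \tag{15}$$
with a tree of depth at most $\exp(C\delta^{-20})$.

For the general case, put $R=\int\|x\|\,d\mu$. By (9) with $r=\varepsilon R/(4I)$, there is a $(1/r)$-Lipschitz function $\tilde f$ with values in $[0,1]$ and $\|f-\tilde f\|_1\le\varepsilon/4$. Condition $\mu$ on the ball $\{\|x\|\le4R/\varepsilon\}$, whose complement has measure at most $\varepsilon/4$. Rescale the norm so that this ball has diameter $1$. The Lipschitz constant of $\tilde f$ becomes $K=32I/\varepsilon^2$.

After an affine change of variables, we are in the normalized setting. Apply (15) to $\tilde f/K$ with $\delta=c\varepsilon/K$, multiply the approximant by $K$, and truncate it to $[0,1]$. This gives the required tree. A tree of depth $m$ has fewer than $2^m$ cuts, which gives the last assertion. ∎

For the $\ell^\infty$-norm, the extreme points of the dual ball are the vectors $\pm e_i$. Applying Theorem 1 to the functions in (10) and rounding $g$ gives Friedgut's theorem in its usual form.

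**Corollary 5.** *Let $\mu$ be a log-concave measure on $[0,1]^n$, for instance the uniform measure on a convex body in the cube. Let $I\ge1$ and $0<\varepsilon\le1/2$. If $\sum_iI_i(A)\le I$, there is a set $B$ determined by at most $\exp\exp((I/\varepsilon)^C)$ coordinates such that $\mu(A\triangle B)\le\varepsilon$.*

There is no restriction here on the correlations between the coordinates. The tribes example shows that $e^{cI}$ coordinates may be needed even for Lebesgue measure.

Under a symmetry assumption, Proposition 3 yields concentration of measure for every norm.

**Corollary 6.** *Let $n\ge2$, and let $\mu$ be log-concave with support of diameter at most $1$ for a norm $\|\cdot\|$. Suppose that $\mu$, the norm and a $1$-Lipschitz function $f$ are invariant under a group of linear maps acting irreducibly on $\mathbb R^n$. Then*
$$\operatorname{Var}_\mu(f)\le C(\log n)^{-1/10}.$$

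*Proof.* We may assume that $n$ is large, that $f$ is bounded and that $\mu$ is isotropic, so that the group is orthogonal. The function $u$ in (12) is invariant. By irreducibility, the symmetric matrix $\int\nabla u\otimes\nabla u\,d\mu$ is scalar. Proposition 3 thus gives $(1-\dim E/n)\int|\nabla u|^2d\mu\le C\delta^2$. Choose $\delta=C(\log n)^{-1/20}$ so that $\dim E\le n/2$, and apply (6) to $u$. ∎

## 3. Log-concavity and geometric influences

The preceding argument loses a power of the logarithm. For the $\ell^\infty$-norm, a dual argument gives the correct power. A bound on the covariance is now necessary: if $\mu$ is uniform on a thin neighborhood of the diagonal of $[-1,1]^n$, all influences of the half-space $\{\sum_ix_i>0\}$ are of order $1/n$.

**Theorem 7.** *Let $\mu$ be a log-concave measure on $[-R,R]^n$, $R\ge1$, with covariance at most the identity. Let $A$ be a Borel set with $\mu(A)=a\in(0,1)$, and put $L=\log^+(1/\max_iI_i(A))$. Then*
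$$\sum_{i=1}^nI_i(A)\ \ge\ c\,a(1-a)\,\frac{L/R}{\log(2+L/R)}.$$

Fix a parameter $h\ge3R$ and put $\sigma=R/h$. In the next two statements, we replace $\mu$ by its convolution with a Gaussian measure of very small variance. The new measure is log-concave, its potential $V$ is smooth on $\mathbb R^n$, and its covariance is at most $2\,\mathrm{Id}$. We may also assume that
$$\int e^{d(x)/\sigma}\,d\mu\le2, \tag{16}$$
where $d(x)$ is the $\ell^\infty$-distance from $x$ to the cube.

The first step is the expansion of small sets for the norm
$$N(z)=\max\big(|z|_\infty/\sigma,\ |z|\big),$$
whose dual we denote by $N_*$.

**Lemma 8.** *If $\varphi\ge0$ is integrable and locally Lipschitz, and $\mu(\varphi>0)\le e^{-h}$, then*
$$\int\varphi\,d\mu\le C\int N_*(\nabla\varphi)\,d\mu.$$

*Proof.* Let $B$ have measure $b=e^{-\ell}$ with $\ell\ge h$, and let $\mu_B$ be the conditional measure. By (6), every Euclidean $1$-Lipschitz function $F$ with mean zero satisfies $\int e^{cF}d\mu\le2$. Jensen's inequality gives $\int F\,d\mu_B\le C\ell$. By duality, $\mu_B$ and $\mu$ have a coupling of Euclidean cost at most $C\ell$.

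In the same way, (16) gives $\int d(x)\,d\mu_B\le C\sigma\ell$. Since $|x-y|_\infty\le2\sigma h+d(x)+d(y)$, the coupling also has cost at most $C\ell$ for the norm $N$.

For $\tau>0$, take $B=\{\varphi\ge2\tau\}$. Apply (8) for the norm $N$, with
$$\nu_0=\mathbf 1_B\,\mu,\qquad\nu_1=b\mu,\qquad f=\min\big((\varphi-\tau)_+/\tau,\,1\big).$$
Here $W\le C\ell b$. With $t=3/\ell$ and $r=4C\ell$, we have $\nu_t\le e^{-3}\mu$, and we obtain
$$\frac34\,\mu(\varphi\ge2\tau)\le e^{-3}\mu(\varphi>\tau)+\frac{12C}\tau\int_{\{\tau<\varphi<2\tau\}}N_*(\nabla\varphi)\,d\mu.$$
This is trivially true if $\mu(B)=0$. Integrate over $\tau>0$ and use $3/8>e^{-3}$. ∎

The second step improves the Poincaré inequality outside a bounded number of coordinates. The proof is a nonlinear form of Hörmander's $L^2$-method. The Bochner identity it uses is the flat case of the one in [O-S].

**Proposition 9.** *Let $g$ be smooth and bounded, with mean zero and $\|g\|_2=1$. There is a set $J$ of at most $Ce^{2h}$ coordinates such that, for every Lipschitz function $\varphi$,*
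$$\int g\varphi\,d\mu\ \le\ C\,\Big\|\,\sigma\log\frac1\sigma\,\sum_{i=1}^n|\partial_i\varphi|+h\sum_{i\in J}|\partial_i\varphi|\,\Big\|_2.$$

*Proof.* Call a vector field $v\in L^2(\mu)$ *admissible* if $\int\langle v,\nabla\varphi\rangle d\mu=\int g\varphi\,d\mu$ for all $\varphi\in H^1(\mu)$. By (6), some admissible field has $\int|v|^2d\mu\le C$. It suffices to find $J$ and an admissible $v$ such that
$$\int\max_{i\notin J}v_i^2\,d\mu\le C\sigma^2\log^2\frac1\sigma,\qquad\int|v|^2\,d\mu\le\frac C{\sigma^2}. \tag{17}$$
Indeed, $1/\sigma\le h$, and the Cauchy–Schwarz inequality then gives the result.

Let $p$ be the least even integer with $p\ge4+\log(1/\sigma)$. For $J\subset\{1,\dots,n\}$, put
$$M_J(v)=\Big(\sigma^p+\sum_{i\notin J}v_i^p\Big)^{1/p},\qquad\Phi_J(v)=\tfrac12M_J(v)^2+\tfrac12\sigma^2|v|^2.$$
Let $Q(J)$ be the minimum of $\int\Phi_J(v)\,d\mu$ over admissible fields. Since $M_J(v)^2\le\sigma^2+|v|^2$, we have $Q(J)\le C$.

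Choose $J$ to minimize
$$Q(J)+\frac{\sigma^{10}e^{-h}}p\,\#J.$$
Comparison with the empty set gives $\#J\le Cp\,\sigma^{-10}e^h\le C'e^{2h}$. Let $v$ be the minimizing field for this $J$. It satisfies the second bound in (17). Write $M=M_J(v)$ and, for $i\notin J$,
$$\xi_i=v_i/M,\qquad\varphi_i=M^2\xi_i^p.$$
From now on, all sums are over $i\notin J$. Note that $\sum\xi_i^p\le1$.

Adding $i$ to $J$ lowers $M^2$ by $M^2(1-(1-\xi_i^p)^{2/p})\ge2\varphi_i/p$. By the choice of $J$, it follows that $\int\varphi_i\,d\mu\le\sigma^{10}e^{-h}$. Lemma 8 therefore applies to $(\varphi_i-\sigma^{10})_+$, once we know that $v$ is smooth. Moreover, $\varphi_i\le v_i^4/\sigma^2$, so $\min(\varphi_i,\sigma^{10})\le\sigma^4v_i^2$. Since $M^2\le\sigma^2+\sum\varphi_i$, we get
$$m:=\int M^2\,d\mu\ \le\ C\sigma^2+C\int\sum N_*(\nabla\varphi_i)\,d\mu. \tag{18}$$

We next establish the smoothness of $v$ and bound its derivative. For $y\in\mathbb R^n$, put
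$$\Delta(y)=\sum\xi_i^{p-2}y_i^2,\qquad\ell(y)=\sum\xi_i^{p-1}y_i,$$
so that $\ell(y)^2\le\Delta(y)$. The Hessian $H$ of $\Phi_J$ at $v$ is given by
$$\langle Hy,y\rangle=(p-1)\big(\Delta(y)-\ell(y)^2\big)+\ell(y)^2+\sigma^2|y|^2. \tag{19}$$
In particular, $\sigma^2\mathrm{Id}\le H\le p\,\mathrm{Id}$.

Let $u$ minimize $\int(\Phi_J^*(\nabla u)-gu)\,d\mu$ in $H^1(\mu)$, where $\Phi_J^*$ is the Legendre transform. A minimizer exists by (6). The Euler–Lagrange equation says that $\nabla\Phi_J^*(\nabla u)$ is admissible, and convexity shows that this field is the minimizer $v$. The equation is uniformly elliptic with smooth data, so $u$ is smooth by interior regularity [Gi]. Differentiating $\nabla u=\nabla\Phi_J(v)$ gives
$$Dv=H^{-1/2}BH^{1/2},\qquad\text{where } B=H^{-1/2}\,\nabla^2u\,H^{-1/2}.$$
The matrix $B$ is symmetric, so $\operatorname{Tr}((Dv)^2)=|B|^2$.

Write $\operatorname{div}_\mu v=\operatorname{div}v-\langle\nabla V,v\rangle$, so that $\operatorname{div}_\mu v=-g$. A direct computation gives
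$$\operatorname{div}_\mu\big((Dv)v+gv\big)=|B|^2+\langle\nabla^2V\,v,v\rangle-g^2.$$
Integrate against $\chi^2$, where $0\le\chi\le1$ is a smooth cutoff. Since $V$ is convex,
$$\int\chi^2|B|^2d\mu\le1+2\int\chi\,|\nabla\chi|\,|v|\,(|Dv|+|g|)\,d\mu.$$
Here $|Dv|\le\sqrt p\,|B|/\sigma$ and $v\in L^2(\mu)$. Letting $\chi\to1$ with $\sup|\nabla\chi|\to0$, we obtain
$$\int|B|^2\,d\mu\le1. \tag{20}$$

We can now estimate the right-hand side of (18). Define a linear map $S$ by
$$(Sy)_i=\xi_i^{p/2-1}\big(py_i-(p-2)\xi_i\ell(y)\big),\qquad i\notin J.$$
Expanding the square and using (19), we find
$$|Sy|^2\le p^2\big(\Delta(y)-\ell(y)^2\big)+4\ell(y)^2\le2p\,\langle Hy,y\rangle.$$
Thus $|SH^{-1/2}B|\le\sqrt{2p}\,|B|$. By the chain rule,
$$\langle\nabla\varphi_i,z\rangle=M\xi_i^{p/2}\,\big(SH^{-1/2}B\,H^{1/2}z\big)_i.$$
If $N(z)\le1$, then (19) gives $|H^{1/2}z|^2\le\sigma^2(1+p\sum\xi_j^{p-2})$. Apply the Cauchy–Schwarz inequality to each row of $SH^{-1/2}B$, and then to the sum over $i$. This yields
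$$\sum N_*(\nabla\varphi_i)\le\sqrt2\,p\,\sigma\,|B|\,M\Big(1+\sum\xi_i^{p-2}\Big)^{1/2}. \tag{21}$$

Put $\gamma=2/(p-2)$. Hölder's inequality gives $\sum\xi_i^{p-2}\le(|v|^2/M^2)^\gamma$. A second application, with $m\ge\sigma^2$, gives
$$\int M^2\sum\xi_i^{p-2}\,d\mu\le m^{1-\gamma}\Big(\int|v|^2d\mu\Big)^\gamma\le m\,(C\sigma^{-4})^\gamma\le C'm,$$
where the last step uses the choice of $p$. Together with (18), (20) and (21), this shows that $m\le C\sigma^2+Cp\sigma\sqrt m$. Hence $m\le Cp^2\sigma^2$, which is the first bound in (17). ∎

The last step passes from $L^2$ to $L^1$, in the spirit of E. Milman's equivalence between the Poincaré and isoperimetric inequalities [M].

*Proof of Theorem 7.* By passing to the complement, assume that $a\le1/2$. We may also assume that all influences are finite. By (10), choose a smooth $f$ with $\|f-\mathbf 1_A\|_1<a/100$ and with each $\|\partial_if\|_1$ at most $I_i(A)$, up to an arbitrarily small error. The Gaussian regularization of $\mu$ converges in total variation, so it changes these quantities and $a$ arbitrarily little. We omit these errors, which disappear in the limit.

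Suppose that some norm satisfies
$$\operatorname{Cov}_\mu(f,\varphi)\le C\sqrt a\,\Big(\int\|\nabla\varphi\|_*^2\,d\mu\Big)^{1/2} \tag{22}$$
for all Lipschitz $\varphi$. We claim that $P:=\int\|\nabla f\|_*\,d\mu\ge ca$.

To see this, take $\tilde f$ from (9) with $r=a/(100P)$, and let $\varphi$ be the truncation of $3\tilde f-1$ to $[0,1]$. The set $\{|\tilde f-\mathbf 1_A|\ge1/3\}$ has measure at most $6a/100$. Outside this set, $\varphi=\mathbf 1_A$ and $\nabla\varphi=0$. Hence
$$\operatorname{Cov}_\mu(f,\varphi)\ge a(1-a)-\frac{7a}{100}\ge\frac a4,\qquad\int\|\nabla\varphi\|_*^2\,d\mu\le\frac{CP^2}a.$$
Inserting these bounds in (22) proves the claim.

Since $\operatorname{Var}_\mu(f)\le2a$, inequality (6) gives (22) for $\|\cdot\|_*=|\cdot|_1$. Thus $\sum_iI_i(A)\ge ca$, which proves the theorem when $L\le C_1R$. Assume now that $L>C_1R$, with $C_1$ large, and take $h=L/6$.

If $a\le e^{-L/4}$, Lemma 8 applies to $(f-\frac12)_+$. Since $N_*(\cdot)\le\sigma|\cdot|_1$, it gives $ca\le\sigma\sum_iI_i(A)$. This is enough, because $\sigma=6R/L$.

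If $a>e^{-L/4}$, apply Proposition 9 to the centered and normalized function $f$. It gives (22) for the weighted $\ell^1$-norm appearing there. By the claim,
$$ca\ \le\ \sigma\log\frac1\sigma\,\sum_iI_i(A)+Che^{2h}e^{-L}.$$
The last term is at most $Ce^{-L/2}$, which is at most $ca/2$ when $C_1$ is large. The theorem follows. ∎

We conclude with the extension of (1) and (2) announced in the introduction.

**Corollary 10.** *Let $\mu$ be a log-concave measure on $\mathbb R^n$, $n\ge3$, with covariance at most the identity. Suppose that $\int e^{|x_i|^\alpha}d\mu\le2$ for every $i$ and some $1\le\alpha<\infty$, or that $\alpha=\infty$ and $\mu$ is supported in $[-1,1]^n$. Then every Borel set $A$ with $\mu(A)=a$ satisfies*
$$\max_iI_i(A)\ \ge\ c\,a(1-a)\,\frac{(\log n)^{1-1/\alpha}}{n\log\log n}.$$
*Without any assumption on the tails, (4) holds for every isotropic log-concave $\mu$ and every Borel set $A$ with $\frac14\le\mu(A)\le\frac34$.*

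*Proof.* Assume $0<a\le1/2$, and choose $R\ge1$ with $\mu(|x|_\infty>R)\le a/4$. For the first assertion we can take $R=(\log(8n/a))^{1/\alpha}$, and for the second $R=16\int|x|_\infty d\mu$.

Condition $\mu$ on $[-R,R]^n$ and contract the space by a factor $\sqrt2$. The new measure satisfies the hypotheses of Theorem 7. The measure of $A$ now lies in $[3a/4,4/7]$, and its influences are multiplied by at most $2$.

If the original $\max_iI_i(A)$ is at least $\frac12\sqrt{a/n}$, both assertions hold. Otherwise, Theorem 7 applies with $L\ge\frac12\log(n/a)$. Then $L/R\ge c(\log n)^{1-1/\alpha}$ in the first case, and $L/R\ge c\log n/\int|x|_\infty d\mu$ in the second. Since $x\mapsto x/\log(2+x)$ is increasing, the conclusions follow on dividing by $n$. ∎

The product examples of [K-M-S], and tribes for $\alpha=\infty$, show that the power of $\log n$ is optimal for each $\alpha$. If $\mu$ and $A$ are invariant under a transitive group of permutations of the coordinates, all influences are equal. Corollary 10 then bounds the $\ell^\infty$-perimeter $\sum_iI_i(A)$ from below by $c\,a(1-a)(\log n)^{1-1/\alpha}/\log\log n$. Up to the factor $\log\log n$, this extends the isoperimetric inequality for transitive sets of [K-M-S] to dependent coordinates. That factor arises only from the exponent $p$ in Proposition 9, where the $\ell^\infty$-norm is replaced by a smooth norm.

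## References

[A] T. Austin. On the failure of concentration for the $\ell_\infty$-ball. Israel J. Math. 211, 221–238 (2016).

[B-K] K. Balasubramanian, S. Kasiviswanathan. A dimension-free bound on the Poincaré constant of isotropic log-concave measures. arXiv:2610.07728 (2026).

[B-K-L] P. Bizeul, B. Klartag, J. Lehec. Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474 (2026).

[Bob] S. Bobkov. Isoperimetric and analytic inequalities for log-concave probability measures. Ann. Probab. 27, 1903–1921 (1999).

[B-K-K-K-L] J. Bourgain, J. Kahn, G. Kalai, Y. Katznelson, N. Linial. The influence of variables in product spaces. Israel J. Math. 77, 55–64 (1992).

[Bou] R. Bouyrie. An unified approach to the Junta theorem for discrete and continuous models. arXiv:1702.00753 (2017).

[C-C-Z] Z. Chen, Z. Chen, X. Zhang. Discrete isoperimetric inequalities via curvature. arXiv:2609.24687 (2026).

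[CE-G-H] D. Cordero-Erausquin, W. Gangbo, C. Houdré. Inequalities for generalized entropy and optimal transportation. Contemp. Math. 353, 73–94 (2004).

[CE-L] D. Cordero-Erausquin, M. Ledoux. Hypercontractive measures, Talagrand's inequality, and influences. Geometric Aspects of Functional Analysis, Lecture Notes in Math. 2050, 169–189 (2012).

[DP-F] N. De Ponti, S. Farinelli. Indeterminacy estimates, eigenfunctions and lower bounds on Wasserstein distances. arXiv:2104.12097 (2021).

[E] R. Eldan. Gaussian-width gradient complexity, reverse log-Sobolev inequalities and nonlinear large deviations. Geom. Funct. Anal. 28, 1548–1596 (2018).

[F] E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. Combinatorica 18, 27–35 (1998).

[G-M] W. Gangbo, R. McCann. The geometry of optimal transportation. Acta Math. 177, 113–161 (1996).

[Gi] E. Giusti. Direct methods in the calculus of variations. World Scientific (2003).

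[G-G] B. Graham, G. Grimmett. Influence and sharp-threshold theorems for monotonic measures. Ann. Probab. 34, 1726–1745 (2006).

[K-K-L] J. Kahn, G. Kalai, N. Linial. The influence of variables on Boolean functions. 29th Symposium on Foundations of Computer Science, 68–80 (1988).

[K-M-S] N. Keller, E. Mossel, A. Sen. Geometric influences. Ann. Probab. 40, 1135–1166 (2012).

[K-L] B. Klartag, J. Lehec. Affirmative resolution of Bourgain's slicing problem using Guan's bound. Geom. Funct. Anal. 35 (2025).

[K-L-M-M] F. Koehler, N. Lifshitz, D. Minzer, E. Mossel. Influences in mixing measures. 56th ACM Symposium on Theory of Computing (2024).

[L-L] J.-M. Lasry, P.-L. Lions. A remark on regularization in Hilbert spaces. Israel J. Math. 55, 257–266 (1986).

[L] M. Ledoux. The concentration of measure phenomenon. Math. Surveys and Monographs 89. Amer. Math. Soc. (2001).

[L-T] M. Ledoux, M. Talagrand. Probability in Banach spaces. Springer (1991).

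[L-S] L. Lovász, M. Simonovits. Random walks in a convex body and an improved volume algorithm. Random Structures Algorithms 4, 359–412 (1993).

[M] E. Milman. On the role of convexity in isoperimetry, spectral gap and concentration. Invent. Math. 177, 1–43 (2009).

[N] S. Nadimpalli. Optimal sparsification of Gaussian processes. arXiv:2606.19763 (2026).

[O-S] S. Ohta, K.-T. Sturm. Bochner–Weitzenböck formula and Li–Yau estimates on Finsler manifolds. Adv. Math. 252, 429–448 (2014).

[O] OpenAI. A dimension-free logarithmic Sobolev inequality for subgaussian log-concave measures. Preprint, github.com/openai/math (2026).

[T] M. Talagrand. On Russo's approximate zero-one law. Ann. Probab. 22, 1576–1587 (1994).

[V] C. Villani. Optimal transport, old and new. Springer (2009).
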